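# Which codes between polar and Reed–Muller achieve capacity?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polar codes and Reed–Muller (RM) codes are spanned by two different sets of rows of one matrix, and both achieve capacity on every binary memoryless symmetric (BMS) channel. The known proofs are unrelated, and neither covers the selections of rows that lie in between.

We determine the asymptotic performance under optimal decoding of every decreasing monomial code, on every BMS channel. This is the class of row selections that respect the standard reliability partial order. We prove that the mutual information of such a code is given, up to an error $\epsilon$ per symbol, by a min-cut formula over linear codes whose length depends only on $\epsilon$. This gives a necessary and sufficient condition for achieving capacity, up to the deletion of a vanishing fraction of rows. Polar and RM codes both meet the condition. So does a continuum of codes joining them, and so do the interpolating codes of Mondelli, Hassani and Urbanke on the erasure channel. We also show that every ordering of the rows that respects divisibility of monomials polarizes, which answers a question of Abbe and Ye.

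## I. Introduction

Two rules are known to turn the matrix $G_m=\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]^{\otimes m}$ into a capacity-achieving code of length $n=2^m$. The polar rule keeps the rows that are reliable under successive decoding [2]. The RM rule keeps the heaviest rows [3]–[5]. At constant rate, the two rules disagree on a constant fraction of the rows.

Abbe and Ye [1] set out to explain both codes by one mechanism. They proved that the rows polarize in the RM ordering as well as in the polar ordering, and they asked whether many other orderings do. Behind this lies a broader question: *which sets of rows of $G_m$ achieve capacity?*

The natural setting is the class of decreasing monomial codes [10], [11]. These are the selections that are closed under the channel-independent partial order on the rows. The class contains the polar codes, the RM codes, and hybrids proposed to combine their advantages [12], [13]. A typical hybrid has many rows that are unreliable in the polar ordering, so Arıkan's analysis does not apply to it. It also lacks the doubly transitive symmetry used for RM codes.

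### A. Recent progress

RM codes were shown to achieve capacity on the binary erasure channel (BEC) in [3]. For all BMS channels this was proved in [4] under bit error and in [5] under block error. Further proofs use many overlapping subspaces [6], [8], nesting [14], or the entropic polynomial Freiman–Ruzsa theorem [7]. The last of these works within the polarization framework of [1]. On the BEC, the gap to capacity is now known to be $n^{-1/2+o(1)}$ [9].

These results concern RM codes or codes with comparable symmetry. For codes strictly between polar and RM, the evidence in [12], [13] is numerical. We know of no earlier criterion that covers the whole class.

### B. This paper

A code can fail for an evident reason. Cut the coordinates into short blocks, fix a linear code $L$ on one block, and consider the codewords that lie in $L$ on every block. They cannot carry more information per block than $L$ does. If there are too many of them, decoding is impossible.

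We prove that for decreasing monomial codes *this is the only obstruction*. More precisely, the mutual information equals the best bound obtained in this way, up to $\epsilon n$. The block size needed depends only on $\epsilon$, and not on the length, the code or the channel.

The proof borrows three ideas. The first is to restrict the code to subspaces at a small cost in rate [4], [5]. The second is to decorrelate estimates by choosing these subspaces at random [6]. The third is to obtain linear structure from the theorem of Gowers, Green, Manners and Tao [15], as [7] does for RM codes. For RM codes, symmetry forces the resulting subspace to be trivial. Here it need not be, and our task is to show that it is an optimal cut, even when the code has structure at every scale. The formula itself resembles the subgroup constraints known for group codes [16].

## II. Background

### A. Monomial codes

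Coordinates are indexed by $z\in\mathbb F_2^m$. The rows of $G_m$ are the evaluation vectors of the monomials $x^A=\prod_{i\in A}z_i$, for $A\subseteq[m]$. For a family $D$ of subsets of $[m]$, let $C_D$ be the span of $\{x^A:A\in D\}$.

**Definition 1.** The family $D$ is *down-closed* if $B\subseteq A\in D$ implies $B\in D$. It is *decreasing* if, in addition, $(A\setminus\{i\})\cup\{j\}\in D$ whenever $A\in D$, $i\in A$, $j\notin A$ and $j>i$.

The RM families $\{A:|A|\le r\}$ are decreasing. Unions and intersections of decreasing families are decreasing.

Logarithms are to base 2. Throughout, $W$ is a BMS channel with finite output alphabet and capacity $I(W)$. For a linear code $C$, let $X$ be uniform on $C$, let $Y$ be the channel output, and put
$$I_W(C)=I(X;Y).$$
All cosets of a subcode $C'\subseteq C$ are equivalent by channel symmetry, so
$$I_W(C)=I(X\bmod C';Y)+I_W(C').\tag{1}$$
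Observing only an information set gives
$$I_W(C)\ge I(W)\dim C.\tag{2}$$

For disjoint sets of coordinates $S$ and $\Sigma$, write $\mathsf i(S\mid\Sigma)=I(X_S;Y_S\mid Y_\Sigma)$ and $\mathsf i(S)=\mathsf i(S\mid\emptyset)$. This quantity equals $H(Y_S\mid Y_\Sigma)$ minus a constant times $|S|$. It therefore obeys the chain rule, and it does not increase when $\Sigma$ grows.

**Definition 2.** A sequence of families $D_m$ is *good for $W$* if one can delete $o(n)$ rows so that the remaining code has vanishing block error probability on $W$. It *achieves capacity* if also $|D_m|/n\to I(W)$.

### B. Polarization

Let $U_A$, $A\subseteq[m]$, be independent uniform bits, and send $\sum_AU_Ax^A$ through $W$. Given an ordering of the subsets, let $U_{<A}$ denote the bits that precede $U_A$, and set
$$H_A=H(U_A\mid Y,U_{<A}),\qquad Z_A=Z(U_A\mid Y,U_{<A}).$$
Here $Z$ is the Bhattacharyya parameter. It bounds the error probability, it does not increase under further conditioning, and it satisfies $Z^2\le H\le Z$. The chain rule gives $\sum_AH_A=n(1-I(W))$.

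An ordering is *monotone* if $A$ precedes $B$ whenever $A\supsetneq B$. The polar and RM orderings are monotone.

In the polar ordering, the bit-channel $W^A$ is obtained from $W$ by applying, for $i=1,\dots,m$ in turn, the "$-$" transform if $i\in A$ and the "$+$" transform otherwise. We call
$$\mathcal P_m(W)=\{A:I(W^A)>1/2\}$$
the polar family. It is decreasing [10], [11], and it achieves capacity on $W$ [2].

## III. Main results

Fix $0\le k\le m$. A *$k$-block* is a set of $2^k$ coordinates obtained by fixing $z_{k+1},\dots,z_m$. For $A\subseteq\{k+1,\dots,m\}$, define a code of length $2^k$ by
$$F_A=\operatorname{span}\{x^B:B\subseteq[k],\ A\cup B\in D\}.$$
The *$k$-profile* of $D$ is the random code $F=F_A$, where $A$ is uniform. Let
$$\Phi_k(D,W)=2^{-k}\min_L\Big\{I_W(L)+\mathbb E\big[\dim F-\dim(F\cap L)\big]\Big\},$$
where $L$ ranges over the linear codes of length $2^k$.

**Theorem 1 (Min-cut formula).** *For every $\epsilon>0$ there is an integer $k(\epsilon)$ with the following property. For all $m\ge k\ge k(\epsilon)$, every decreasing family $D$ on $[m]$, and every BMS channel $W$,*
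$$\Phi_k(D,W)-\epsilon\ \le\ \frac{I_W(C_D)}{n}\ \le\ \Phi_k(D,W).$$
*The upper bound holds for every $k\le m$.*

The upper bound remains valid if the monomials in $z_{k+1},\dots,z_m$ are replaced by any other basis. Thus, for a decreasing selection of rows, no matrix $G_k\otimes G$ with $G$ invertible carries more than $\epsilon n$ bits above what $G_m$ carries. This includes a uniformly random $G$.

The next theorem gives the formula an operational meaning. It also answers the question in [1] about other polarizing orderings.

**Theorem 2 (Every monotone ordering polarizes).** *For every monotone ordering and every BMS channel $W$,*
$$\frac1n\sum_AH_A(1-H_A)\le\frac4{\sqrt m}.$$
*Moreover, for every integer $s\ge1$, the fraction of rows with $Z_A\le2^{-2^s}$ is at least $I(W)-(s+3+\log m)/\sqrt m$.*

**Corollary 1.** *Every down-closed family $D$ contains a subfamily of at least $I_W(C_D)-O(n\log m/\sqrt m)$ rows whose code has block error probability at most $1/n$ under successive decoding. Conversely, a linear subcode of $C_D$ with vanishing error probability has dimension at most $I_W(C_D)+o(n)$.*

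Hence the minimum cut equals, asymptotically, the largest number of rows of $D$ that can be used reliably. Asking when almost all rows can be used gives our criterion.

**Theorem 3 (Which codes achieve capacity).** *For a sequence of decreasing families $D_m$ and a BMS channel $W$, the following are equivalent.*

1. *The sequence is good for $W$.*
2. *$H(X\mid Y)=o(n)$ for $X$ uniform on $C_{D_m}$.*
3. *For every fixed $k$ and every linear code $L$ of length $2^k$, the $k$-profiles satisfy*
$$\limsup_{m\to\infty}\ \mathbb E\dim(F\cap L)\le I_W(L).\tag{3}$$

For RM codes of limiting rate $R$, the profile is asymptotically the full space with probability $R$ and zero otherwise. By (2), condition (3) then holds exactly when $R\le I(W)$, in agreement with [4], [5], [7]. Since (3) is linear in the law of the profile, it also reaches codes far from both RM and polar codes.

**Theorem 4 (Between polar and RM).** *Let $W'$ be a BMS channel with $I(W')>0$, and let $\theta\in(0,1]$. Let $W$ be $W'$ followed by an erasure with probability $1-\theta$. Let $\mathcal R^1_m\subseteq\mathcal R^2_m$ be RM families with limiting rates $R_1\le R_2$. Then*
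$$D_m=\mathcal R^1_m\cup\big(\mathcal P_m(W')\cap\mathcal R^2_m\big)$$
*has limiting rate $R=R_1+(R_2-R_1)I(W')$, and it is good for $W$ if and only if $R\le I(W)$.*

Take $\theta=1$, $R_1=(1-\lambda)I(W)$ and $R_2=R_1+\lambda$. As $\lambda$ runs from $0$ to $1$, we obtain a path of capacity-achieving codes from the RM code to the polar code, on every BMS channel.

## IV. Proof outline

Write $C=C_D$. For a linear code $L$ of length $2^k$, let $C[L]$ consist of the codewords of $C$ whose restriction to every $k$-block lies in $L$. The quantity minimized in $\Phi_k$ is
$$\operatorname{cut}(L)=\frac{\dim C-\dim C[L]}{n}+\frac{I_W(L)}{2^k}.\tag{4}$$

This bound is tight if two things hold: the coset of $C[L]$ can be decoded, and $C[L]$ carries as much information per block as $L$ does. We start with the trivial cut, for which the first property holds. We then refine the cut for as long as the second property fails.

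**Theorem 5 (Refining a cut).** *For every $\epsilon\in(0,1)$ and $k\ge0$ there is $k'>k$ with the following property. Let $m\ge k'$, let $D$ be decreasing, and let $W$ be a BMS channel. Let $L$ be a linear code of length $2^k$ such that*
$$\frac{I_W(C[L])}{n}<\frac{I_W(L)}{2^k}-\epsilon.\tag{5}$$
*Then there is a linear code $L'$ of length $2^{k'}$ with $C[L']\subseteq C[L]$ such that, for $X$ uniform on $C[L]$,*
$$\frac{\dim L'}{2^{k'}}\le\frac{\dim L}{2^k}-\frac\epsilon4,\qquad H\big(X\bmod C[L']\mid Y\big)\le\frac{\epsilon^2}{4}\,n.$$

Condition (5) implies that the outputs outside a block reveal something about that block. We look for two almost independent views of the block, each about as informative as the two together. The Freiman–Ruzsa theorem then shows that each view essentially reveals the block modulo one fixed subspace. That subspace defines $L'$.

The difficulty is to find the two views. Restricting the code to a subspace is cheap only for variables of large index. Random subspaces of this kind separate the distant coordinates, but they all contain the same neighborhood of the block, and this neighborhood is far larger than the block.

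We resolve this by choosing the scale. At a suitable scale, a thin random part of the neighborhood predicts the outputs of the block almost as well as the whole neighborhood does. The two views can then use disjoint parts of it.

## V. Conclusion

The first-order performance of a decreasing monomial code under optimal decoding depends only on its profile on a bounded number of variables. Polar codes and RM codes are two solutions of the same linear inequalities (3).

The results have clear limits. The proof gives an enormous $k(\epsilon)$, so it says nothing useful about finite-length scaling. It provides no efficient decoder. Our notion of achieving capacity allows the deletion of $o(n)$ rows, and we do not settle the exact equality between the twin code and the RM code conjectured in [1]. Two questions seem natural next. Can $k(\epsilon)$ be taken polynomial in $1/\epsilon$? Is it enough to minimize over monomial codes $L$?

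## VI. Proofs

### A. Four technical lemmas

**Lemma 1.** *Let $D$ be decreasing and let $L$ be a linear code of length $2^k$.*

*(a) $C[L]=\bigoplus_{A\subseteq\{k+1,\dots,m\}}(F_A\cap L)\otimes x^A$. In particular, $\dim C[L]=2^{m-k}\,\mathbb E\dim(F\cap L)$.*

*(b) $C[L]$ is invariant under the maps $z\mapsto z+e_i$ and $z\mapsto z+z_je_i$, for $k<i<j$.*

*(c) Let $T\subseteq\{k+1,\dots,m\}$ and $V=\{z:z_T=0\}$. For $X$ uniform on $C[L]$,*
$$\frac{\mathsf i(V)}{|V|}\le\frac{I_W(C[L])}{n}+\sum_{i\in T}\frac1{2\sqrt i}.$$

*Proof.* (a) A codeword has the form $\sum_Af_A(z_1,\dots,z_k)\,x^A$ with $f_A\in F_A$. Its restrictions to the $k$-blocks are the sums $\sum_{A\subseteq A'}f_A$. By Möbius inversion, all these sums lie in $L$ if and only if all the $f_A$ do.

(b) If $i\in A$, the two substitutions send $x^A$ to $x^A+x^{A\setminus\{i\}}$ and to $x^A+x^{(A\setminus\{i\})\cup\{j\}}$. They fix all other monomials. Hence they preserve $C$, as observed in [10]. They also permute the $k$-blocks without changing positions inside a block. The translation statement holds for every $i>k$.

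(c) Let $A\subseteq[m]$ be uniform, and put
$$\delta_i=\Pr(A\setminus\{i\}\in D)-\Pr(A\in D)=\mathbb E\big[1_D(A)(-1)^{1\{i\in A\}}\big]\ge0.$$
For $j<i$, replacing $j$ by $i$ injects the members of $D$ that contain $j$ but not $i$ into those that contain $i$ but not $j$. Thus $\delta_j\ge\delta_i$. Bessel's inequality gives $\sum_j\delta_j^2\le1/4$, so $\delta_i\le1/(2\sqrt i)$.

Now remove the variables of $T$ in decreasing order. At each step the remaining family is decreasing, and the next variable $i$ still has $i-1$ predecessors. Therefore
$$\Pr(A\setminus T\in D)-\Pr(A\in D)\le\sum_{i\in T}\frac1{2\sqrt i}.\tag{6}$$

By (a), the rate of the restriction of $C[L]$ to $V$ exceeds the rate of $C[L]$ by
$$2^{-k}\,\mathbb E\big[\dim(F_{A\setminus T}\cap L)-\dim(F_A\cap L)\big],$$
where now $A\subseteq\{k+1,\dots,m\}$ is uniform. Since $F_A\subseteq F_{A\setminus T}$, this is at most $2^{-k}\,\mathbb E[\dim F_{A\setminus T}-\dim F_A]$, which is the left side of (6).

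Finally, let $V'$ range over the cosets of $V$. Data processing for relative entropy gives
$$\sum_{V'}\mathsf i(V')-I(X;Y)=\sum_{V'}H(Y_{V'})-H(Y)\le\sum_{V'}H(X_{V'})-H(X).$$
All cosets are equivalent by (b). Dividing by $n$ proves (c). ∎

In the next three lemmas, $X$ is uniform on a linear code, $P$ is a set of coordinates, and
$$h(\Sigma)=H(X_P\mid Y_\Sigma).$$

**Lemma 2.** *Suppose that $X_P$ always lies in a linear code $L_P$, and that $\Sigma\cap P=\emptyset$. Then*
$$I_W(L_P)-\mathsf i(P\mid\Sigma)\le\dim L_P-h(\Sigma).$$

*Proof.* Let $\mu$ be the output law on $P$ when the input is uniform on $L_P$. By symmetry, $D_{\rm KL}(W^P(\cdot\mid x)\,\|\,\mu)=I_W(L_P)$ for every $x\in L_P$. An input law $p$ on $L_P$ therefore has mutual information $I_W(L_P)-D_{\rm KL}(pW^P\|\mu)$. By data processing, the last divergence is at most $\dim L_P-H(p)$. Apply this to the law of $X_P$ given $Y_\Sigma$, and average. ∎

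For independent copies $(X',Y')$ and $(X'',Y'')$ of $(X,Y)$, define
$$d(\Sigma',\Sigma'')=H(X'_P+X''_P\mid Y'_{\Sigma'},Y''_{\Sigma''})-\tfrac12h(\Sigma')-\tfrac12h(\Sigma'')\ \ge0.$$

**Lemma 3.** *For every $N$ there is $\rho(N)>0$ with the following property. Suppose that $|P|\le N$ and that $\Sigma'$ is fixed. Let $\Sigma''$ be a random set that contains each element of $\Sigma'$ with probability at most $\rho(N)$. Then*
$$\mathbb E\,h(\Sigma'\cup\Sigma'')\le\mathbb E\Big[\tfrac12h(\Sigma')+\tfrac12h(\Sigma'')-d(\Sigma',\Sigma'')\Big]+4.$$

*Proof.* Let $G=\mathbb F_2^P$, and let $\pi$ be the output involution of $W$. Write $Y_z=\pi^{X_z}(E_z)$, where the $E_z$ are i.i.d. with law $W(\cdot\mid0)$ and independent of $X$. Let $\nu_\Sigma(a)$ be the posterior probability, given $Y_\Sigma$, of the true value of $X_P$ plus $a$. By linearity and symmetry, the probability vector $\nu_\Sigma$ is a function of $E_\Sigma$ alone.

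Fix $\Sigma''$ for now. Let $p'$ and $p''$ be the posteriors of $X_P$ given $Y_{\Sigma'}$ and given $Y_{\Sigma''}$. Estimate $X_P$ by the law proportional to $p'(x)p''(x)+|G|^{-2}$. Conditional entropy is at most the logarithmic loss of any estimate, so
$$h(\Sigma'\cup\Sigma'')\le\mathbb E\,\Psi(\nu_{\Sigma'},\nu_{\Sigma''}),\qquad
\Psi(\nu',\nu'')=\log\frac{\langle\nu',\nu''\rangle+|G|^{-1}}{\nu'(0)\nu''(0)+|G|^{-2}}.$$

Suppose first that $\nu'$ and $\nu''$ are computed from independent copies of the system. Then $\langle\nu',\nu''\rangle$ is the posterior probability of the true value of $X'_P+X''_P$. Its reciprocal has mean at most $|G|$, so Jensen's inequality gives
$$\mathbb E\log\big(\langle\nu',\nu''\rangle+|G|^{-1}\big)\le1-H(X'_P+X''_P\mid Y'_{\Sigma'},Y''_{\Sigma''}).$$
Also $\mathbb E[-\log\nu'(0)]=h(\Sigma')$ and $\mathbb E[-\log\nu''(0)]=h(\Sigma'')$. In the independent case, therefore,
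$$\mathbb E\,\Psi\le\tfrac12h(\Sigma')+\tfrac12h(\Sigma'')-d(\Sigma',\Sigma'')+1.\tag{7}$$

It remains to bound the effect of the shared noise. The function $\Psi$ is continuous on a product of two simplices. It is therefore within $1$, uniformly, of a finite sum $\sum_af_a(\nu')g_a(\nu'')$. The number $B=\sum_a\|f_a\|_\infty\|g_a\|_\infty$ can be bounded in terms of $N$ alone.

Let $f=f_a(\nu_{\Sigma'})$, and let $f=\sum_{S\subseteq\Sigma'}f^{=S}$ be its Efron–Stein decomposition [17, Ch. 8]. Then
$$\operatorname{Var}\big(\mathbb E[f\mid E_{\Sigma''}]\big)=\sum_{\emptyset\ne S\subseteq\Sigma'\cap\Sigma''}\|f^{=S}\|_2^2.$$
The average of this over $\Sigma''$ is at most $\rho\operatorname{Var}f$. By Cauchy–Schwarz, the average of $|\operatorname{Cov}(f,g_a(\nu_{\Sigma''}))|$ is at most $\sqrt\rho\,\|f_a\|_\infty\|g_a\|_\infty$.

Thus sharing the noise changes $\mathbb E\Psi$ by at most $2+B\sqrt\rho$ on average. Choose $\rho(N)$ so that $B\sqrt{\rho(N)}\le1$, and use (7). ∎

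For random variables in a finite-dimensional vector space over $\mathbb F_2$, the entropic Ruzsa distance is
$$d[\xi;\zeta]=H(\xi+\zeta)-\tfrac12H(\xi)-\tfrac12H(\zeta),$$
computed with independent copies. It is nonnegative and satisfies the triangle inequality. We use the following result.

**Theorem A** ([15, Theorem 1.8]). *For all $\xi$ and $\zeta$ there is a subspace $M$ such that $d[\xi;U_M]+d[\zeta;U_M]\le11\,d[\xi;\zeta]$, where $U_M$ is uniform on $M$.*

**Lemma 4.** *Let $d=d(\Sigma',\Sigma'')$. There is a subspace $M\subseteq\mathbb F_2^P$ such that*
$$H(X_P\bmod M\mid Y_{\Sigma'})\le24d,\qquad\dim M\le h(\Sigma')+24d.$$

*Proof.* Let $\xi_y$ have the law of $X_P$ given $Y_{\Sigma'}=y$, and let $\zeta_w$ have its law given $Y_{\Sigma''}=w$. Then $d$ is the mean of $d[\xi_y;\zeta_w]$ over independent $y$ and $w$.

Fix $w$ with $\mathbb E_y\,d[\xi_y;\zeta_w]\le d$. Some $y$ has $d[\xi_y;\zeta_w]\le d$, so Theorem A gives a subspace $M$ with $d[\zeta_w;U_M]\le11d$. By the triangle inequality, $\mathbb E_y\,d[\xi_y;U_M]\le12d$.

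For every $\xi$,
$$2d[\xi;U_M]=2H(\xi\bmod M)+\dim M-H(\xi).$$
The right side is at least $\dim M-H(\xi)$. It is also at least $H(\xi\bmod M)$, because $H(\xi)\le H(\xi\bmod M)+\dim M$. Take $\xi=\xi_y$ and average. ∎

### B. Proof of Theorem 5

Let $X$ be uniform on $C[L]$, and put $\iota=I_W(L)/2^k$ and $r=\dim L/2^k$.

*Parameters.* Set
$$J=\lceil1920/\epsilon^3\rceil,\qquad b=\lceil2^{J+3}/\epsilon\rceil,\qquad k_1=k+J.$$
For $a=1,\dots,b$, make the following choices in turn:

- an integer $t_a\ge1$ with $2^{-t_a}\le\rho(2^{k_a})$;
- an integer $\ell_a\ge k_a$ with $Jt_a/\sqrt{\ell_a}\le\epsilon/(4b)$;
- $k_{a+1}=\ell_a+Jt_a$ and $T_a=\{\ell_a+1,\dots,k_{a+1}\}$.

Let $k'=k_{b+1}$. This number depends only on $k$ and $\epsilon$. Put $T=\bigcup_aT_a$ and $V=\{z:z_T=0\}$. By (5) and Lemma 1(c),
$$\mathsf i(V)/|V|\le\iota-7\epsilon/8.\tag{8}$$

*Step 1: choosing a scale.* For $1\le a\le b+1$, let
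$$P_a=\{z\in V:z_j=0\text{ for all }j>k_a\},\qquad u_a=\frac{\mathsf i(P_a\mid V\setminus P_a)}{|P_a|}.$$
The set $V$ is partitioned into translates of $P_a$, which are equivalent by Lemma 1(b). The chain rule and (8) give $u_a\le\iota-7\epsilon/8$.

All the $u_a$ lie in $[0,1]$, so some $a\le b$ satisfies $u_{a+1}-u_a\le1/b$. Fix this $a$, and write $P=P_a$, $Q=P_{a+1}$ and $t=t_a$. Then $J\le|P|\le2^{k_a}$. Since the variables in $T_a$ vanish on $V$,
$$Q=\{z\in V:z_j=0\text{ for all }j>\ell_a\}.\tag{9}$$

*Step 2: thinning the neighborhood.* The set $Q$ is partitioned into translates of $P$. Keep each translate other than $P$ independently with probability $\tau$, and let $\Theta_\tau$ be the union of those kept. Define
$$u(\tau)=\frac{\mathbb E\,\mathsf i\big(P\mid\Theta_\tau\cup(V\setminus Q)\big)}{|P|}.$$
This function is nonincreasing, and $u(1)=u_a$.

Order the translates by independent uniform labels in $[0,1]$, and expand $\mathsf i(Q\mid V\setminus Q)$ by the chain rule. Translation symmetry gives $\int_0^1u(\tau)\,d\tau=u_{a+1}$. Hence $\tau\,(u(\tau)-u_a)\le1/b$, and
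$$u(2^{-J})\le u_a+2^J/b\le\iota-3\epsilon/4.$$

The set $P$ is a union of $k$-blocks, so $X_P$ lies in a direct sum of copies of $L$. Lemma 2 now gives
$$\mathbb E\,h\big(\Theta_{2^{-J}}\cup(V\setminus Q)\big)\le(r-3\epsilon/4)|P|.\tag{10}$$

*Step 3: two views.* Split $T_a$ into consecutive intervals $T^1<\dots<T^J$ of length $t$. For $0\le j\le J$, let $V_j$ be the subspace on which the variables in
$$(T\setminus T_a)\cup T^1\cup\dots\cup T^j$$
vanish. Thus $V_0\supseteq\dots\supseteq V_J=V\supseteq Q$. Put
$$h_j=\mathbb E\,h\big(\Theta_{2^{-j}}\cup(V_j\setminus Q)\big).$$
By (10), we have $0\le h_0\le\dots\le h_J\le(r-3\epsilon/4)|P|$. Fix $j<J$ with
$$h_{j+1}-h_j\le|P|/J.\tag{11}$$

Draw $\Theta_{2^{-j}}$, and split its translates into two sets $\Theta'$ and $\Theta''$ by fair coins. These sets are disjoint, and each has the law of $\Theta_{2^{-j-1}}$.

Let $z_>$ denote the variables with index above $\max T^{j+1}$. Independently, draw a uniform linear map $\Lambda$ from these variables to $\mathbb F_2^{T^{j+1}}$, and let $g(z)=z+\Lambda(z_>)$. The permutation $g$ preserves $C[L]$ by Lemma 1(b). It also preserves $V_j$ and fixes $Q$ pointwise. Define
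$$\Sigma'=\Theta'\cup(V_{j+1}\setminus Q),\qquad\Sigma''=\Theta''\cup g(V_{j+1}\setminus Q).$$
Then $\mathbb Eh(\Sigma')=\mathbb Eh(\Sigma'')=h_{j+1}$. Both sets lie in $\Theta_{2^{-j}}\cup(V_j\setminus Q)$, so $\mathbb Eh(\Sigma'\cup\Sigma'')\ge h_j$.

Condition on $\Theta'$ and $\Theta''$. No point of $\Theta'$ lies in $\Sigma''$. A point $z\in V_{j+1}\setminus Q$ has $z_>\ne0$ by (9). It lies in $\Sigma''$ only if $\Lambda(z_>)=0$, which has probability $2^{-t}\le\rho(2^{k_a})$.

Lemma 3 therefore applies, and it gives $h_j\le h_{j+1}-\mathbb E\,d(\Sigma',\Sigma'')+4$. By (11) and $|P|\ge J$,
$$\mathbb E\,d(\Sigma',\Sigma'')\le5|P|/J.$$

*Step 4: the new cut.* Combining the last bound with the bound on $h_{j+1}$,
$$\mathbb E\Big[h(\Sigma')+\frac{\epsilon J}{20}\,d(\Sigma',\Sigma'')\Big]\le(r-\epsilon/2)|P|.$$
Fix a realization for which the bracket is at most its mean. Both terms are nonnegative, so
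$$h(\Sigma')\le(r-\epsilon/2)|P|,\qquad24\,d(\Sigma',\Sigma'')\le\frac{480}{\epsilon J}|P|\le\frac{\epsilon^2}4|P|.$$
Lemma 4 gives a subspace $M\subseteq\mathbb F_2^P$ with
$$\dim M\le(r-\epsilon/4)|P|,\qquad H(X_P\bmod M\mid Y)\le\frac{\epsilon^2}4|P|.\tag{12}$$

The set $P$ is a coordinate subspace. Its cosets are its translates by vectors supported on the remaining variables, all of which have index above $k$.

Let $L'$ consist of the words on $\mathbb F_2^{k'}$ that lie in $M$ on every coset of $P$ and in $L$ on every $k$-block. Then $C[L']\subseteq C[L]$, and $L'$ has rate at most $\dim M/|P|\le r-\epsilon/4$.

The coset $X\bmod C[L']$ is determined by the restrictions of $X$ to the $n/|P|$ cosets of $P$, each taken modulo $M$. By Lemma 1(b), each of these satisfies the entropy bound in (12). Summing the bounds completes the proof. ∎

### C. Proof of Theorem 1

By Lemma 1(a), $\Phi_k$ is the minimum of (4) over codes of length $2^k$. The code $C[L]$ lies in a direct sum of $2^{m-k}$ copies of $L$. Applying (1) twice gives
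$$I_W(C)\le\dim C-\dim C[L]+I_W(C[L])\le n\operatorname{cut}(L).$$
This is the upper bound. Replacing $L$ by $L\oplus L$ leaves (4) unchanged, so $\Phi_k$ is nonincreasing in $k$.

For the lower bound, let $\epsilon\in(0,1)$. Start with $k=0$ and $L=\mathbb F_2$, so that $C[L]=C$. Apply Theorem 5 for as long as (5) holds. Each application lowers the rate of $L$ by at least $\epsilon/4$, so there are at most $4/\epsilon$ applications. All the values of $k$ and $k'$ that arise are therefore bounded by a function $k^*(\epsilon)$. We assume $m\ge k^*(\epsilon)$.

By (1), each application satisfies
$$I_W(C[L])\ge\dim C[L]-\dim C[L']-\frac{\epsilon^2}4n+I_W(C[L']).$$
Sum these inequalities. The final code $L$ violates (5), so
$$I_W(C)\ge\dim C-\dim C[L]-\epsilon n+n\Big(\frac{I_W(L)}{2^k}-\epsilon\Big)=n\big(\operatorname{cut}(L)-2\epsilon\big).$$
The theorem follows with $k(\epsilon)=k^*(\epsilon/2)$. ∎

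### D. Proof of Theorem 2

Let $1\le t\le m/2$, and let $T\subseteq[m]$ have size $t$. The given ordering induces an ordering of the subsets of $[m]\setminus T$. For $A\subseteq[m]\setminus T$, let $H_A^T$ and $Z_A^T$ be the parameters of this induced ordering at length $2^{m-t}$. We claim that
$$Z_A\le(Z_A^T)^{2^t}.\tag{13}$$
For $t=1$ and the RM ordering, this is the squaring inequality of [1].

For $w\in\mathbb F_2^T$, the restriction of the transmitted word to $z_T=w$ has coefficients
$$U_B^w=\sum_{S\subseteq\operatorname{supp}w}U_{B\cup S},\qquad B\subseteq[m]\setminus T.$$
These bits are independent and uniform. By monotonicity, if $B$ precedes $A$, then so does every $B\cup S$. Also, $A\cup S$ precedes $A$ whenever $S\ne\emptyset$.

Hence $U_{<A}$ determines all the bits $U_B^w$ with $B$ before $A$, and all the differences $U_A^w+U_A$. Together with $Y$, this information amounts to $2^t$ independent observations of $U_A$. Each has Bhattacharyya parameter $Z_A^T$, which proves (13).

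Since $Z^2\le H$, we obtain $Z_A^{2^{1-t}}\le H_A^T$. Choose $T$ uniformly, and then $A\subseteq[m]\setminus T$ uniformly. The mean of $H_A^T$ is $1-I(W)$.

The set $A$ is uniform given its size, and its size is $\operatorname{Bin}(m-t,\frac12)$. The total variation distance between $\operatorname{Bin}(j,\frac12)$ and $\operatorname{Bin}(j+1,\frac12)$ is half the largest point mass of the former, so it is at most $1/(2\sqrt j)$. The law of $A$ is therefore within $t/\sqrt m$ of uniform, and
$$\frac1n\sum_AZ_A^{2^{1-t}}\le1-I(W)+\frac t{\sqrt m}.\tag{14}$$

For the first assertion we may assume $m\ge4$ and take $t=2$. Since $H_A\le Z_A$, the average of $\sqrt{H_A}-H_A$ is at most $2/\sqrt m$. Now use $\sqrt x-x\ge x(1-x)/2$ on $[0,1]$.

For the second assertion we may assume $s+3+\log m<\sqrt m$. Take $t=s+1+\lceil\frac12\log m\rceil$, which is at most $m/2$. If $Z_A>2^{-2^s}$, then $Z_A^{2^{1-t}}\ge1-1/\sqrt m$. By (14), the fraction of such rows is at most $1-I(W)+(t+1)/\sqrt m$. ∎

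### E. Proofs of Corollary 1 and Theorem 3

List the sets outside $D$ by decreasing size, and then the sets in $D$ by decreasing size. This ordering is monotone, and
$$\sum_{A\in D}(1-H_A)=I_W(C_D).$$
Let $\mathcal G=\{A:Z_A\le n^{-2}\}$. Theorem 2 with $s=\lceil\log(2m)\rceil$ gives
$$\sum_{A\notin\mathcal G}(1-H_A)\le nI(W)-|\mathcal G|+1=O(n\log m/\sqrt m).$$
Hence $|D\cap\mathcal G|\ge I_W(C_D)-O(n\log m/\sqrt m)$. Freeze all the other rows. By channel symmetry and the union bound, successive decoding fails with probability at most $1/n$. The converse follows from Fano's inequality and (1). This proves Corollary 1.

Since $H(X\mid Y)=|D|-I_W(C_D)$, Corollary 1 shows that conditions 1 and 2 of Theorem 3 are equivalent. By Theorem 1, the quantity
$$2^{-k}\max_L\big\{\mathbb E\dim(F\cap L)-I_W(L)\big\}$$
is at most $H(X\mid Y)/n$ for every $k$. It is at least $H(X\mid Y)/n-\epsilon$ for $k=k(\epsilon)$. There are finitely many $L$ for each $k$, so conditions 2 and 3 are equivalent. ∎

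### F. Proof of Theorem 4

The family $D_m$ is decreasing. Fix $k$, and let $F$ and $F^{\mathcal P}$ be the $k$-profiles of $D_m$ and $\mathcal P_m(W')$. Let $r_1\le r_2$ be the orders of the two RM families.

With probability $1-o(1)$, the size $|A|$ is not within $k$ of $r_1$ or $r_2$. In that case $F_A$ is the full space if $|A|<r_1$, equals $F_A^{\mathcal P}$ if $r_1<|A|<r_2$, and is zero if $|A|>r_2$.

The polarization martingale converges almost surely to a limit in $\{0,1\}$ [2]. Therefore, for large fixed $j$, the code $F_A^{\mathcal P}$ agrees with a function of $A\cap[j]$ with probability close to one, uniformly in $m\ge j$. Changing $A\cap[j]$ changes which of the three cases occurs only with probability $o(1)$. Thus $F^{\mathcal P}$ is asymptotically independent of the case, and
$$\mathbb E\dim(F\cap L)=R_1\dim L+(R_2-R_1)\,\mathbb E\dim(F^{\mathcal P}\cap L)+o(1).\tag{15}$$
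Taking $k=0$ and $L=\mathbb F_2$ gives the limiting rate $R$. It also shows that $R\le I(W)$ is necessary.

The polar family is good for $W'$, so Theorem 3 gives $\mathbb E\dim(F^{\mathcal P}\cap L)\le I_{W'}(L)+o(1)$.

Next, $I_W(L)\ge\theta I_{W'}(L)$. Indeed, expand $I_{W'}(L)$ by the chain rule over the coordinates. Each term survives the erasures with probability $\theta$, and erasing earlier outputs can only increase it.

Using (2) and $I(W)=\theta I(W')$, we can now bound (15) by
$$\Big(\frac{R_1}{I(W)}+\frac{R_2-R_1}{\theta}\Big)I_W(L)+o(1)=\frac R{I(W)}\,I_W(L)+o(1).$$
If $R\le I(W)$, then (3) holds, and Theorem 3 completes the proof. ∎

## VII. Additional results

### A. The codes of Mondelli, Hassani and Urbanke

For transmission over $\operatorname{BEC}(p)$, the construction in [12] selects the $Rn$ rows that are most reliable, in the polar ordering, for the better channel $\operatorname{BEC}(\alpha p)$. The choice $\alpha=1$ gives the polar code. At a fixed length, letting $\alpha\to0$ gives the RM rule.

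**Corollary 2.** *For every $p\in(0,1)$ and every fixed $\alpha\in(0,1]$, these codes with $R=1-p$ achieve capacity on $\operatorname{BEC}(p)$, in the sense of Definition 2.*

### B. Finitely many influential variables

Recall the quantities $\delta_1\ge\delta_2\ge\cdots$ from the proof of Lemma 1. When only finitely many of them stay positive, the criterion becomes a finite list of inequalities.

**Corollary 3.** *Suppose that $\delta_{k+1}\to0$ along a sequence of decreasing families, for some fixed $k$. Then the sequence is good for $W$ if and only if (3) holds for this one value of $k$.*

For example, consider the Plotkin sum $(u\mid u+v)$, where $u$ lies in an RM code of limiting rate $R_u$, and $v$ lies in an RM code of smaller order and limiting rate $R_v$. Corollary 3 applies with $k=1$. Checking the five linear codes of length two shows that the sequence is good exactly when
$$R_u\le I(W^+)\qquad\text{and}\qquad R_u+R_v\le2I(W).$$
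Thus every split of the capacity between the RM split $(I(W),I(W))$ and the polar split $(I(W^+),I(W^-))$ works. No split beyond the polar one does.

## VIII. Proofs of the additional results

### A. Proof of Corollary 2

Apply uniformly random polar transforms to $W'=\operatorname{BEC}(\alpha p)$. Let $2^{-\lambda_j}$ be the erasure probability after $j$ steps, and let $s_j$ be the number of "$+$" steps among them. A "$+$" step doubles $\lambda_j$, and a "$-$" step lowers it by at most one. Hence $\lambda_j2^{-s_j}$ decreases to a limit $\xi\ge0$.

Given the first $j$ steps, we have $\xi\ge2^{-s_j}(\lambda_j-\Gamma)$, where $\Gamma$ is the sum of $2^{s_j-s_i}$ over the later "$-$" steps $i$. Its mean is $\frac12\sum_{i\ge0}(3/4)^i=2$. The conditional probability that $\xi=0$ is therefore at most $2/\lambda_j$.

It follows that $\xi>0$ almost surely on the event $\lambda_j\to\infty$. On that event, $\log\lambda_m-(m-|A|)$ converges to a finite limit. Off that event, $\lambda_m\to0$ almost surely.

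The probability that $|A|$ falls in any interval of bounded length tends to zero. So the $Rn$ rows with the largest $\lambda_m$ differ in only $o(n)$ rows from $\mathcal P_m(W')\cap\mathcal R^2_m$, where $\mathcal R_m^2$ is an RM family of limiting rate $R_2=(1-p)/(1-\alpha p)$.

Changing $o(n)$ rows does not affect goodness. Apply Theorem 4 with $R_1=0$ and $\theta=R_2$. ∎

### B. Proof of Corollary 3

Fix $k'>k$ and put $q=2^{k'-k}$. All of $\delta_{k+1},\dots,\delta_{k'}$ tend to zero. With probability $1-o(1)$, therefore, the $k'$-profile is the direct sum $F^q$ of $q$ copies of the $k$-profile.

Let $L$ be a linear code of length $2^{k'}$, and number its $k$-blocks $1,\dots,q$. Let $L_j$ be the projection onto block $j$ of the words of $L$ that vanish on all earlier blocks. Then
$$\dim(F^q\cap L)\le\sum_j\dim(F\cap L_j).$$
For $X$ uniform on $L$, with $X_j$ and $Y_j$ the input and output on block $j$,
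$$I_W(L)\ge\sum_jI(X_j;Y_j\mid X_1,\dots,X_{j-1})=\sum_jI_W(L_j).$$
Hence (3) at level $k$ implies (3) at level $k'$. It also implies (3) at the levels below $k$, by taking direct sums. Theorem 3 completes the proof. ∎
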